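\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{Optimal Regularity for Stationary Solutions of the Bernoulli Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider critical points, not necessarily minimizing, of functionals of Bernoulli type
$$
\int |\nabla u|^2+\chi ,
$$
where $u$ may be vector valued and $\chi$ is any bounded phase function. We show that an $H^1$ function which is stationary under domain variations, and weakly harmonic where it does not vanish, is locally Lipschitz. This holds in every dimension, and $u$ is not assumed to have a sign or to be continuous.

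It follows that the Lipschitz hypothesis in the free boundary theory of Kriventsov and Weiss, which they conjectured to be indispensable, can be removed.

The same theorem covers the two-phase and the vectorial problems.
\end{abstract}

\section{Introduction}
This paper establishes the interior Lipschitz estimate, in every dimension, for critical points of Bernoulli functionals. The unknown is a function $u=(u_1,\dots,u_m)\in H^1(B_1;\R^m)$, $B_1\subset\R^n$, with stress tensor
$$
T(u)=\sum_{j=1}^m\big(|\nabla u_j|^2I-2\nabla u_j\otimes\nabla u_j\big).
$$
It is required to satisfy, in the sense of distributions in $B_1$,
\begin{align}
\dv\big(T(u)+\chi I\big)&=g-2\sum_{j}f_j\nabla u_j,\label{inner}\\
\dv(u_i\nabla u_j)&=\nabla u_i\cdot\nabla u_j+u_if_j\qquad(1\le i,j\le m).\label{outer}
\end{align}
Here $\chi$, $f$ and $g$ are bounded measurable functions with values in $\R$, $\R^m$ and $\R^n$.

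The principal case is $f=0$, $g=0$. Then \eqref{inner} says that $\int|\nabla u|^2+\chi$ is stationary under deformations of the domain, and \eqref{outer} is the weak form of the statement that $u$ is harmonic in $\{u\ne0\}$. The choices
$$
\chi=\one_{\{u>0\}}\ \ (u\ge0),\qquad \chi=\lambda_+\one_{\{u>0\}}+\lambda_-\one_{\{u<0\}},\qquad \chi=\one_{\{u\neq0\}}\ \ (m\ge2)
$$
give the one-phase, the two-phase and the vectorial problem. The term $f$ allows for a right hand side. The term $g$ allows for a Lipschitz weight $Q$, by taking $\chi=Q\one_{\{u\ne0\}}$ and $g=\one_{\{u\ne0\}}\nabla Q$.

The one-phase solution $u=\max(x_n,0)$ shows that nothing better than Lipschitz continuity can be true. For minimizers this regularity goes back to \cite{AC} and \cite{ACF}. A general critical point, however, cannot be compared with a competitor, and it does not come with a pointwise condition on the free boundary. Kriventsov and Weiss \cite{KW} therefore made a Lipschitz bound part of their definition of a variational solution. They asked whether the bound is automatic, and conjectured that it is not \cite[Remark 3.1]{KW}. We prove that it is.

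\begin{thm}\label{main1}
Let $n,m\ge1$ and let $u\in H^1(B_1;\R^m)$ satisfy \eqref{inner} and \eqref{outer} with bounded $\chi$, $f$ and $g$. Then $u$ is locally Lipschitz, and
$$
\|\nabla u\|_{L^\infty(B_{1/2})}\le C\Big(\|u\|_{L^2(B_1)}+\|\chi\|_{L^\infty(B_1)}^{1/2}+\|f\|_{L^\infty(B_1)}+\|g\|_{L^\infty(B_1)}^{1/2}\Big),
$$
with $C=C(n,m)$.
\end{thm}

Let us discuss the hypothesis \eqref{outer}. For continuous $u$ it is equivalent to $\Delta u=f$ in $\{u\ne0\}$, see Lemma \ref{basic}. It thus holds for every $H^1$ function that meets the requirements of \cite{KW} other than the Lipschitz bound. It cannot be dropped from the theorem. In the complex plane the map
$$
u=\big(|\operatorname{Re}\sqrt z|,\ |\operatorname{Im}\sqrt z|\big)
$$
has $T(u)=0$ and satisfies \eqref{outer} for $i=j$, but it is not Lipschitz. The need for \eqref{outer} in the vectorial case was pointed out in \cite{DHN}. The conjecture in \cite{KW} can also be read as a statement about scalar solutions of \eqref{inner} alone, with no equation in $\{u\ne0\}$. That version is disproved for $n=2$ in \cite{DHN}, and we do not address it for $n\geq 3$.

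We next describe what was known. Solutions of this kind were studied by Weiss \cite{W} as singular limits in combustion theory. In \cite{KW} it is shown that the free boundary of a Lipschitz one-phase solution is rectifiable and has locally finite measure.

De Philippis, Hirsch and Nahon \cite{DHN} proved the Lipschitz estimate in the plane for $\chi=\one_{\{u\ne0\}}$, both for scalar functions and, under \eqref{outer}, for vector valued ones. Their scalar argument rests on the fact that, for $n=2$, equation \eqref{inner} determines $T(u)$ from $\chi$ through the Beurling transform. For $n\ge3$ the equation is underdetermined as a linear system for $T(u)$.

In higher dimensions the closest result is due to Restrepo \cite{R}, who considers solutions that are assumed to be H\"older continuous. He shows that they are Lipschitz in the one-phase case. For a more general phase function, including that of the two-phase problem, he obtains a Lipschitz estimate up to a factor $\sqrt{\log}$.

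Theorem \ref{main1} removes the H\"older assumption and the logarithmic loss in these results, and it extends the vectorial theorem of \cite{DHN} to all dimensions.

The scheme of our proof is taken from the work of Andersson, Lindgren and Shahgholian on the no-sign obstacle problem \cite{ALS1,ALS2}. They project the solution, at each scale, onto a finite dimensional space of model solutions. The change in the projection from one scale to the next is governed by the density of the coincidence set. If one only uses that the density is bounded, a logarithm is lost. Their observation is that, where the projection is large, the densities are dominated by a geometric sequence, so that the changes can be summed. The scalar planar argument of \cite{DHN} is of the same type.

To use this idea here we need an equation whose source term sits near $\{u=0\}$. Suppose that the slope of $u$ at a zero is large at some scale and grows at the next one. We show that, after a normalization, $u$ is then close to a fold $|x_n|\ee$, with $\ee$ a unit vector, and $\chi$ is small. Assume that this picture persists down to a scale $\ell$. We may then change the sign of $|u|$ on one side of the layer $\{|u|\le2\ell\}$. For the resulting function, one row of \eqref{inner} is a small perturbation of the Laplace equation, with a source supported in the layer. The density of the layer in $B_r$ is at most $C\ell/r$, which is geometric along the scales between $1$ and $\ell$. Hence the projections hardly move until $r$ is comparable to $\ell$. A Liouville theorem excludes that they move at these last scales, so in fact $\ell=0$. This is Proposition \ref{key}.

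The argument requires solutions to be continuous and compact in the strong topology of $H^1$. For $n\ge3$ this is a separate difficulty, since energy could concentrate on sets of codimension two. We resolve it in Proposition \ref{frac}. The functions $u_j^\pm$ are essentially subharmonic, and this allows us to replace $T(u)$ by a positive semidefinite tensor, namely the virial stress of Irving and Kirkwood \cite{IK}; compare Serre's treatment of the Vlasov--Poisson equation \cite{S2}. We project this tensor onto the coordinate hyperplanes and apply Serre's determinant inequality \cite{S1}. The outcome is a fractional derivative of $\nabla u$ in $L^2$. Projections have been used in a similar way for Michael--Simon inequalities in \cite{DP}. A different compactness theorem for quadratic stresses, proved by dimension reduction, appears in the work of Fu, Wang, Wang and Wu on the Liouville equation \cite{FWWW}.

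With the Lipschitz bound at hand, the results of \cite{KW} on the free boundary become available for all solutions. This gives our second theorem.

\begin{thm}\label{main2}
Let $u$ be as in Theorem \ref{main1}.
\begin{itemize}
\item The function $\chi$ belongs to $BV_{\rm loc}(B_1)$. In particular $\{u\ne0\}$ has locally finite perimeter in the vectorial problem. So do $\{u>0\}$ and $\{u<0\}$ in the two-phase problem with distinct $\lambda_\pm>0$.
\item Suppose that $m=1$, $f=0$, $g=0$, and that $\chi\ge\one_{\{u\ne0\}}$ takes only the values $0$ and $1$. Then $\partial\{u\ne0\}\cap B_1$ is countably $\mathcal H^{n-1}$-rectifiable and has locally finite $\mathcal H^{n-1}$ measure.
\end{itemize}
\end{thm}

\subsection{Notation and assumptions}
The following symbols are used without further comment:
$$
\begin{array}{ll}
x=(x',x_n),\ B_r(z),\ B_r=B_r(0)&\text{- points and balls in }\R^n\\
e_n\in\R^n,\ \ee\in\R^m&\text{- the last and the first basis vector}\\
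u=(u_1,u^\perp)&\text{- with $u^\perp=0$ if $m=1$}\\
v^\pm=\max(\pm v,0)&\text{- positive and negative parts}\\
\Lambda=\{u=0\},\ d(x)=\dist(x,\Lambda)&\text{- the zero set and the distance to it}\\
K=\|\chi\|_\infty^{1/2}+\|f\|_\infty+\|g\|_\infty^{1/2}&\text{- the size of the data}\\
(F)_B=|B|^{-1}\int_BF&\text{- the average of $F$ over $B$}\\
\|F\|_{p,r}=\big((|F|^p)_{B_r}\big)^{1/p}&\text{- the averaged $L^p$ norm}
\end{array}
$$
Constants $c,C>0$ depend only on $n$ and $m$.

\begin{definition}
A solution is a function $u\in H^1_{\rm loc}$ satisfying \eqref{inner} and \eqref{outer} with $K<\infty$. It is called pure if $K=0$.
\end{definition}

The class of solutions is invariant under orthogonal transformations of $\R^n$ and of $\R^m$. If $r\le1$ and $M>0$, then $u(z+rx)/(Mr)$ is a solution with data of size at most $K/M$. A solution remains a solution when dummy variables are added. \emph{We therefore assume from now on that $n\ge3$.}

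\section{Preliminary estimates}
Besides standard elliptic theory, the proof of Theorem \ref{main1} uses two results from the literature. The first is due to Serre \cite{S1}.

\begin{thm}[Compensated integrability]\label{serre}
Let $k\ge2$, and let $A$ be a smooth, compactly supported field of symmetric positive semidefinite $k\times k$ matrices on $\R^k$. Then
$$
\int_{\R^k}(\det A)^{\frac1{k-1}}\le C_k\Big(\int_{\R^k}|\dv A|\Big)^{\frac k{k-1}}.
$$
\end{thm}

The second is due to Caffarelli, Jerison and Kenig \cite{CJK}; see also \cite[Chapter 2]{PSU}.

\begin{thm}[Almost monotonicity]\label{cjk}
Let $v_1,v_2\ge0$ be continuous in $B_1$, with $v_1v_2=0$, $v_i(0)=0$ and $\Delta v_i\ge-1$. Then, for $0<r\le1/2$,
$$
\frac1{r^4}\int_{B_r}\frac{|\nabla v_1|^2}{|x|^{n-2}}\int_{B_r}\frac{|\nabla v_2|^2}{|x|^{n-2}}\le C\Big(1+\|v_1\|^2_{L^2(B_1)}+\|v_2\|^2_{L^2(B_1)}\Big)^2.
$$
\end{thm}

We also record what follows from \eqref{outer} alone.

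\begin{lem}\label{basic}
Let $u\in H^1_{\rm loc}$ satisfy \eqref{outer}, and let $a\in\R^m$ be a unit vector. Then
\begin{enumerate}
\item the $L^2$ norm of $\nabla u$ is locally bounded in terms of $\|u\|_{L^2}+\|f\|_\infty$,
\item $\Delta(a\cdot u)^\pm\ge-\|f\|_\infty$.
\end{enumerate}
Moreover, a continuous $u\in H^1_{\rm loc}$ satisfies \eqref{outer} if and only if $\Delta u=f$ in $\{u\ne0\}$.
\end{lem}
\begin{proof}
For $v=a\cdot u$, equation \eqref{outer} gives
\begin{equation}\label{scalarouter}
\int\nabla v\cdot\nabla(v\varphi)=-\int(a\cdot f)v\varphi,\qquad\varphi\in C_c^\infty.
\end{equation}
Taking for $\varphi$ the square of a cutoff function we get (1). With $\kappa=\|f\|_\infty$ we also get $\Delta v^2\ge-\kappa(1+v^2)$. Thus $(1+v^2(x))e^{\sqrt\kappa t}$ is subharmonic in $(x,t)$, and $u$ is locally bounded. By approximation, \eqref{outer} and \eqref{scalarouter} may then be tested with compactly supported functions in $H^1\cap L^\infty$.

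Let $G_\tau(t)=\min\{1,(t/\tau-1)^+\}$ and $0\le\psi\in C_c^\infty$. The choice $\varphi=\psi G_\tau(v)/v$ yields $\int G_\tau(v)\nabla v\cdot\nabla\psi\le\kappa\int\psi$, since $G_\tau'\ge0$. Letting $\tau\to0$, and then replacing $a$ by $-a$, we obtain (2).

Let $u$ be continuous. Near a point where $u_i\ne0$ we test \eqref{outer} with $\psi/u_i$ and find $\Delta u_j=f_j$. Conversely, if this equation holds in $\{u\neq0\}$, we test it with $\psi\operatorname{sign}(u_i)(|u_i|-\tau)^+$ and let $\tau\to0$.
\end{proof}

\section{Compactness and pure solutions}
Let $\mu\ge0$ be a compactly supported measure with $\iint|x-y|^{2-n}d\mu\, d\mu<\infty$. Its Newtonian potential $U^\mu$ satisfies $-\Delta U^\mu=\mu$ and $\nabla U^\mu\in L^2(\R^n)$. We associate to $\mu$ the positive semidefinite matrix valued measure
$$
A^\mu=\frac1{|\partial B_1|}\iint\frac{(x-y)\otimes(x-y)}{|x-y|^n}\Big(\int_0^1\delta_{tx+(1-t)y}\,dt\Big)d\mu(x)\,d\mu(y).
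$$

\begin{lem}\label{virial}
We have $\dv A^\mu=\dv T(U^\mu)$ and $A^\mu(\R^n)=\int_{\R^n}T(U^\mu)$. If $\mu$ is carried by a cube of side $s$, then all but at most one of the eigenvalues of $A^\mu(\R^n)$ are at least $c\,s^{2-n}\mu(\R^n)^2$.
\end{lem}
\begin{proof}
Write $U=U^\mu$ and let $\xi\in C_c^\infty(\R^n;\R^n)$. If $\mu$ is smooth then $\dv T(U)=-2\Delta U\nabla U=2\mu\nabla U$, and symmetrizing in $x$ and $y$ we get
$$
\int T(U):D\xi=\frac1{|\partial B_1|}\iint\frac{(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^n}\,d\mu(x)\,d\mu(y)=\int D\xi:dA^\mu .
$$
The second equality holds for every $\mu$. To extend the first one, convolve $\mu$ with a radial mollifier. The left side converges because $\nabla U\in L^2$. The kernel in the middle is continuous off the diagonal and bounded by $C_\xi|x-y|^{2-n}$. This bound is superharmonic, so it survives the mollification, and dominated convergence applies.

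Now take $\xi=\zeta(x/R)Mx$, with $\zeta$ a cutoff function and $M$ a matrix. Letting $R\to\infty$ gives the formula for $A^\mu(\R^n)$.

Let $\nu_1,\dots,\nu_n$ be orthonormal eigenvectors of this matrix, with eigenvalues $\alpha_1\le\dots\le\alpha_n$. By the formula just proved,
$$
2\alpha_2\ge\alpha_1+\alpha_2=2\sum_{i\ge3}\int|\partial_{\nu_i}U|^2\ge2\int|\partial_{\nu_3}U|^2 .
$$
If $x_0$ is the centre of the cube, then $|\partial_{\nu_3}U|\ge c\,s^{1-n}\mu(\R^n)$ in $B_s(x_0+4\sqrt n\,s\,\nu_3)$. Integration over this ball gives the last claim.
\end{proof}

\begin{prop}\label{frac}
Let $u$ be a solution in $B_1$ with $\|\nabla u\|_{L^2(B_1)}\le1$ and $K\le1$. Then
$$
\|\nabla u\|_{H^\gamma(B_{1/8})}\le C,\qquad \gamma=\frac1{4n}.
$$
\end{prop}
\begin{proof}
Let $w$ run through the $2m$ functions $u_j^\pm$. Then $T(u)=\sum_wT(w)$, and $\Delta w\ge-1$ by Lemma \ref{basic}.

\medskip\noindent{\bf Step 1: A positive tensor with controlled divergence.}
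Fix $0\le\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ in $B_{3/4}$, and put $\mu_w=\zeta(\Delta w+1)\ge0$. This measure has mass at most $C$. By the Sobolev inequality, $|\int\varphi\,d\mu_w|\le C\|\nabla\varphi\|_{L^2(\R^n)}$ for $\varphi\in C_c^\infty(\R^n)$. Hence it has finite energy, and $U_w=U^{\mu_w}$ satisfies $\|\nabla U_w\|_{L^2(\R^n)}\le C$.

The function $h_w=w+U_w$ solves $\Delta h_w=-1$ in $B_{3/4}$, so $|\nabla h_w|\le C$ in $B_{2/3}$. Applying $\dv T(v)=-2\Delta v\nabla v$ to mollifications of $U_w$ and $w$, and passing to the limit, we find
$$
\dv T(U_w)-\dv T(w)=2\mu_w\nabla h_w-2\nabla w\quad\text{in }B_{3/4}.
$$
Take $0\le\psi\in C_c^\infty(B_{2/3})$ with $\psi=1$ in $B_{1/2}$, and set
$$
\A=\psi\Big(\sum_wA^{\mu_w}+(1+\chi)I\,dx\Big).
$$
This measure is positive semidefinite. By \eqref{inner}, Lemma \ref{virial} and the preceding identity, $\dv\A$ is a measure of total mass at most $C$.

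\medskip\noindent{\bf Step 2: Projection onto hyperplanes.}
Partition $\R^n$ by a grid of half-open cubes $Q$ of side $s$. Let $\A_i$ be obtained from $\A$ by deleting row and column $i$, and let $\pi_i:\R^n\to\R^{n-1}$ delete the coordinate $x_i$. Test $\dv\A$ with fields that do not depend on $x_i$ and whose $i$th component is zero. This shows that the divergence of the push-forward $(\pi_i)_\#\A_i$ has mass at most $C$.

Convolve $(\pi_i)_\#\A_i$ with $s^{1-n}\phi(\cdot/s)$, where $\phi\geq 0$ is a fixed mollifier that is positive on $[-1,1]^{n-1}$. On each cube $Q'$ of the projected grid the result is bounded below, as a matrix, by
$$
c\,s^{1-n}\sum_{\pi_iQ=Q'}\A_i(Q).
$$
By Minkowski's determinant inequality, $\det^{1/(n-2)}$ is superadditive on positive semidefinite matrices of order $n-1$. Theorem \ref{serre} with $k=n-1$ therefore gives
\begin{equation}\label{detsum}
\sum_Q\big(\det\A_i(Q)\big)^{\frac1{n-2}}\le C\,s^{\frac{(n-1)^2}{n-2}-(n-1)}=C\,s^{\frac{n-1}{n-2}}.
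\end{equation}

\medskip\noindent{\bf Step 3: The measures $\mu_w$ are spread out.}
Fix $w$, let $\mu$ be the restriction of $\mu_w$ to $B_{1/4}$, and let $s\le1/(4\sqrt n)$. If $\mu(Q)>0$ then $Q\subset B_{1/2}$. Since $Q$ is convex, $\A(Q)\ge A^{\mu|_Q}(\R^n)$. The sum $\sum_i\det\A_i(Q)$ is at least the product of the $n-1$ largest eigenvalues of $\A(Q)$. By Lemma \ref{virial} it is thus at least $c(s^{2-n}\mu(Q)^2)^{n-1}$. Inserting this in \eqref{detsum} we get
$$
\sum_Q\mu(Q)^{\frac{2(n-1)}{n-2}}\le C\,s^{\frac{(n-1)^2}{n-2}} .
$$
By H\"older's inequality,
$$
\sum_Q\mu(Q)^2\le\Big(\sum_Q\mu(Q)\Big)^{\frac2n}\Big(\sum_Q\mu(Q)^{\frac{2(n-1)}{n-2}}\Big)^{\frac{n-2}n}\le C\,s^{n-2+\frac1n}.
$$
Consequently $(\mu\times\mu)\{|x-y|<s\}\le Cs^{n-2+1/n}$. As $2\gamma<1/n$, summing over dyadic values of $s$ gives
$$
\int|\xi|^{2\gamma-2}|\hat\mu(\xi)|^2d\xi=c\iint|x-y|^{2-n-2\gamma}d\mu(x)\,d\mu(y)\le C.
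$$
So $\nabla U^\mu$ is bounded in $H^\gamma(\R^n)$. Finally $\Delta(w+U^\mu)=-1$ in $B_{1/4}$, and hence $\nabla(w+U^\mu)$ is bounded in $C^1(B_{1/8})$.
\end{proof}

For the rest of the paper we fix $p=n/(n-2\gamma)\in(1,2)$, so that $H^\gamma\subset L^{2p}$. We shall use the standard consequence of $\dv T(v)=0$ obtained by testing with radial fields:
\begin{equation}\label{poho}
\frac d{dr}\Big(r^{2-n}\int_{B_r}|\nabla v|^2\Big)=2r^{2-n}\int_{\partial B_r}|\partial_rv|^2\quad\text{for a.e. }r.
\end{equation}

\begin{cor}\label{compact}
There is $\alpha=\alpha(n,m)>0$ such that every solution in $B_2$ satisfies
\begin{equation}\label{holder}
\|u\|_{C^\alpha(B_1)}+\|\nabla u\|_{L^{2p}(B_1)}\le C\big(\|u\|_{L^2(B_2)}+K\big).
\end{equation}
A sequence of solutions that is bounded in $L^2_{\rm loc}$ and has $K\to0$ contains a subsequence converging to a pure solution, locally uniformly and strongly in $H^1_{\rm loc}$.
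\end{cor}
\begin{proof}
The $L^{2p}$ bound and the strong convergence follow from Lemma \ref{basic}, Proposition \ref{frac} and a covering argument. Strong convergence lets us pass to the limit in \eqref{inner} and \eqref{outer}. Only the H\"older estimate remains.

Write $D(u,r)=r^{2-n}\int_{B_r}|\nabla u|^2$. We claim that there are $\vartheta,\delta\in(0,1)$ such that $D(u,1)\le1$ and $K\le\delta$ imply $D(u,1/2)\le\vartheta$. If not, there are solutions with $D(u,1)\le1$, $K\to0$ and $\liminf D(u,1/2)\ge1$. Subtract from each of the functions $u_j^\pm$ its average over $B_1$. By Proposition \ref{frac}, along a subsequence these functions converge strongly in $H^1_{\rm loc}(B_1)$ to the components of a map $v:B_1\to\R^{2m}$. The components are subharmonic, $\dv T(v)=0$, and
$$
D(v,1/2)\ge1\ge D(v,1).
$$
By \eqref{poho}, both inequalities are equalities and $\partial_rv=0$ in $B_1\setminus B_{1/2}$. A subharmonic function on the sphere is constant, so $v$ is constant in this annulus. Then $D(v,1)=2^{2-n}D(v,1/2)<1$, a contradiction.

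After rescaling, the claim reads $D(u,r/2)\le\vartheta\max\{D(u,r),r^2K^2/\delta^2\}$ for $r\le 1$, and it holds around every centre. Iteration and Morrey's lemma give the H\"older estimate.
\end{proof}

From now on solutions are taken to be continuous. The next lemma is proved by Almgren's frequency function and Federer's dimension reduction, as in \cite{CL} and \cite{TT}.

\begin{lem}\label{pure}
Let $u\not\equiv0$ be a pure solution in $B_R$, $R\le\infty$, with $u(0)=0$. Put $H(r)=r^{-n-1}\int_{\partial B_r}|u|^2$.
\begin{enumerate}
\item $H$ is nondecreasing.
\item If $H$ is constant, or if $R=\infty$ and $H$ is bounded, then $u$ is homogeneous of degree one.
\item If $u$ is homogeneous of degree one and $u=|u|a$ for a fixed vector $a$, then $|u|=\beta|x\cdot\nu|$ for some $\beta>0$ and some unit vector $\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N(z,r)=r\int_{B_r(z)}|\nabla u|^2\big/\int_{\partial B_r(z)}|u|^2$. From \eqref{outer} we have $\int_{B_r}|\nabla u|^2=\int_{\partial B_r}u\cdot\partial_ru$ for a.e.\ $r$, and so
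\begin{equation}\label{Hprime}
rH'(r)=2\big(N(0,r)-1\big)H(r)
\end{equation}
where $H>0$. By \eqref{poho} and the Cauchy--Schwarz inequality, $N(z,\cdot)$ is nondecreasing. It is constant only if $u$ is homogeneous about $z$, with that constant as degree. Since $|u|^2$ is subharmonic, $\{H>0\}$ is an interval $(r_0,R)$, and \eqref{Hprime} forces $r_0=0$.

Let $u(z)=0$. By the monotonicity of $N$ and Corollary \ref{compact}, the functions $u(z+r\,\cdot)$, normalized in $L^2(\partial B_1)$, converge along a sequence $r\to0$. The limit is a nonzero pure solution in $\R^n$ that vanishes at the origin and is homogeneous of degree $N(z,0^+)$. We call it a blow-up at $z$. It is continuous, so its degree is positive.

We claim that $N(z,0^+)\ge1$. Otherwise there are nonzero pure solutions in $\R^n$ that are homogeneous of some degree in $(0,1)$. Among them choose $v$ so that the space $L$ of directions in which it is constant has the largest dimension. Suppose that $v(y)=0$ for some $y\notin L$. The frequency of $v$ at $y$ tends to the degree of $v$ as $r\to\infty$, so a blow-up at $y$ again has degree in $(0,1)$. By the homogeneity of $v$, this blow-up is constant along $y$ as well as along $L$. This contradicts the choice of $v$, and hence $\{v=0\}=L$. If $L$ has codimension at least two, it is removable and $v$ is harmonic. If $L$ is a hyperplane, $v$ is linear on each side. In both cases the degree is an integer, and the claim is proved.

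Statement (1) now follows from \eqref{Hprime}. In the two cases of (2), the same formula and the monotonicity of $N$ give $N(0,\cdot)\equiv1$.

For (3), extend $u$ to $\R^n$ by homogeneity. At any zero $z$ we have $1\le N(z,r)\le N(z,\infty)=1$. Thus $u$ is homogeneous of degree one about both $z$ and $0$, and is constant along $z$. So $\Lambda$ is a subspace along which $u$ is constant. If its codimension were at least two, $|u|$ would be a nonnegative harmonic function with a zero. Hence $\Lambda$ is a hyperplane, and $\dv T(u)=0$ says that the slopes on its two sides agree.
\end{proof}

\section{The projections and some technical results}
We now study solutions that resemble a fold over a range of scales. Three small constants will be chosen, in the order $\theta\le1/4$, $\eta\le1/100$, $\e\le\eta$. Until they are fixed, $C$ does not depend on them.

\begin{definition}\label{layerdef}
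For $z\in\Lambda$ we call $u$ flat at $(z,s)$ if
$$
\big|u(x)-|x_n-z_n|\ee\big|\le\e s\quad\text{for }|x-z|\le s.
$$
Let $r\le1/8$ and $0<\ell\le\eta r$. We say that $u$ has a layer of width $\ell$ in $B_r$ if it is a solution in $B_{8r}$ with $u(0)=0$ and $K\le\e$, and is flat at $(z,s)$ for all $z\in\Lambda\cap B_{4r}$ and $\ell\le s\le4r$. In that case we write
$$
\lambda_r=\frac\ell r+Kr .
$$
\end{definition}

The two sides of the fold are represented by the sets
$$
G_\pm=\Big\{u\ne0:\ \Big|\frac u{|u|}-\ee\Big|\le\eta,\ \ |\nabla u\mp\ee\otimes e_n|\le\eta\Big\},
$$
which do not depend on $\ell$ or $r$. On $G_\pm$ we have $\big|\nabla|u|\mp e_n\big|\le2\eta$. In the presence of a layer we also put $\Omega_\pm=G_\pm\cap\{|u|>2\ell\}\cap B_{2r}$.

\begin{lem}\label{geometry}
Given $\eta$, the following holds for small $\e$. Let $u$ have a layer of width $\ell$ in $B_r$.
\begin{enumerate}
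\item Let $x\in B_{2r}$. If $d(x)\le\ell$ then $|u(x)|\le2\ell$. If $d(x)\ge\ell$ then $x\in G_+\cup G_-$ and $d(x)/2\le|u(x)|\le2d(x)$. In particular $\Omega_+$ and $\Omega_-$ are disjoint open sets with union $\{|u|>2\ell\}\cap B_{2r}$.
\item For $\ell\le s\le r$,
$$
\int_{B_r\cap\{d\le s\}}\big(1+|\nabla u|^{2p}\big)\le C\,s\,r^{n-1}.
$$
\item In $\Omega_\pm\cap B_r$ we have $|u_1\mp x_n|\le4\eta r$. Moreover
$$
B_r\cap\{\pm x_n>4\eta r\}\subset\Omega_\pm\cap B_r\subset\{\pm x_n>-4\eta r\}.
$$
\item There are constants $\chi_\pm$ with $|\chi_\pm|\le K^2$ and $|\chi-\chi_\pm|\le3K^2r$ a.e.\ in $\Omega_\pm\cap B_r$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $t=d(x)\leq|x|$ and let $z\in\Lambda\cap B_{4r}$ be a nearest zero. If $t\le\ell$ we use the flatness at $(z,\ell)$. If $t\ge\ell$, then $\tilde u(y)=u(z+ty)/t$ is within $2\e$ of $|y_n|\ee$ in $B_2$. Also $|\Delta\tilde u|\le\e$ in $B_1(y^0)$, where $y^0=(x-z)/t$ is a unit vector. The function $|y_n|$ is harmonic in such a ball only if $y^0=\pm e_n$. By compactness and interior estimates, as $\e\to0$ the point $y^0$ approaches $\pm e_n$, and $(\tilde u,\nabla\tilde u)(y^0)$ approaches $(\ee,\pm\ee\otimes e_n)$.

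(2) Let $\{z^i\}$ be a maximal $s$-separated subset of $\Lambda\cap B_{2r}$. The balls $B_{2s}(z^i)$ cover the domain of integration. Flatness at $(z^i,|z^i-z^j|)$ gives $|z^i_n-z^j_n|\le\e|z^i-z^j|$. So the projections of these points onto $\{x_n=0\}$ are $s/2$-separated, and their number is at most $C(r/s)^{n-1}$. Since $|u|\le8s$ in $B_{4s}(z^i)$, estimate \eqref{holder} shows that each ball contributes at most $Cs^n$.

(3) Let $x\in\Omega_+\cap B_r$. In $\Omega_+$ the function $|u|$ increases with $x_n$. Therefore the segment from $x$ to $(x',r)$ stays in $\Omega_+$. On it $|\partial_nu_1-1|\le\eta$, and flatness at $(0,2r)$ gives $|u_1(x',r)-r|\le2\e r$. This proves $|u_1(x)-x_n|\le4\eta r$, and $\Omega_-$ is treated in the same way. The second inclusion follows because $u_1>0$ in $\Omega_\pm$. If $x\in B_r$ and $\pm x_n>4\eta r$, then $|u(x)|>2\ell$ by flatness, and $x\notin\Omega_\mp$. This is the first inclusion.

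(4) In $\{u\ne0\}$ we have $\Delta u=f$, so that \eqref{inner} reduces to $\nabla\chi=g$. The segment in (3), followed by a horizontal one, joins $x$ to $\pm re_n$ inside $\{u\ne0\}$. The total length is at most $3r$, and we take $\chi_\pm=\chi(\pm re_n)$.
\end{proof}

A one-dimensional solution with $f=0$ and $g=0$ is described by its normal, by the directions of $u$ on the two sides, and by the value of $|\nabla u|^2-\chi$, which is the same on both sides. The projections below measure these parameters.

\begin{definition}\label{proj}
Let
$$
V=\pm\Big(1-\frac{\chi}{|\nabla|u||^2}\Big)^{1/2}\nabla|u|\ \text{ in }G_\pm,\qquad V=e_n\ \text{ elsewhere},
$$
and set
$$
\Pi(r)=(V)_{B_r},\qquad E(r)=\|V-\Pi(r)\|_{p,r}.
$$
Furthermore, let
$$
\Theta_\pm(r)=\frac1r\min_{b\in\R^{m-1}}\ \sup_{G_\pm\cap B_r}|u^\perp-bu_1|,\qquad\Theta=\Theta_++\Theta_-,
$$
and let $b_\pm(r)$ be a minimizer. For $m=1$ we put $\Theta_\pm=0$ and $b_\pm=0$.
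\end{definition}

Suppose that $u$ has a layer in $B_r$. Then $|V-e_n|\le3\eta$. The point $\pm re_n/2$ lies in $G_\pm$, and $u_1\ge r/4$ there. Comparison with $b=0$ thus gives
\begin{equation}\label{bsmall}
\Theta_\pm(r)+|b_\pm(r)|\le\frac9r\sup_{B_r}|u^\perp|\le9\e .
\end{equation}

The next lemma is our substitute for the linear estimates in \cite{ALS2}. The change of sign across the zero set that occurs in its proof is familiar from \cite{CL} and \cite{TT}.

\begin{lem}\label{decay}
The constants $\theta,\eta,\e$ can be chosen, depending only on $n$ and $m$, so that the following holds with some $C_0=C_0(n,m)$. If $u$ has a layer of width $\ell$ in $B_r$, then
\begin{align}
\Theta(\theta r)&\le\tfrac12\Theta(r)+C_0\lambda_r,\label{decayTheta}\\
E(\theta r)&\le\tfrac12E(r)+C_0\big(\Theta(r)+\lambda_r\big)^{1/p}.\label{decayE}
\end{align}
\end{lem}
\begin{proof}
Put $w_\pm=u^\perp-b_\pm(r)u_1$. By \eqref{bsmall} we have $|w_\pm|\le\sqrt2|u|$, and $|\Delta w_\pm|\le2K$ in $\{u\ne0\}$. Steps 1 and 2 are needed only if $m\ge2$.

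\medskip\noindent{\bf Step 1: Proof of \eqref{decayTheta}.}
We treat the upper side and write $w=w_+$, $\Theta_+=\Theta_+(r)$. Let $\phi=(|w|-4\ell)^+$ in $\Omega_+\cap B_r$ and $\phi=0$ in the rest of $B_r$. This function vanishes near $\partial\Omega_+\cap B_r$, where $|u|=2\ell$. Hence $\Delta\phi\ge-2K$ in $B_r$. Also $\phi\le r\Theta_+$, and $\phi=0$ for $x_n\le-4\eta r$. The maximum principle in $B_r\cap\{x_n>-4\eta r\}$ gives
\begin{equation}\label{barrier}
|w|\le C\Theta_+(x_n+4\eta r)+Cr\lambda_r\quad\text{in }\Omega_+\cap B_{3r/4}.
\end{equation}

Let $y=4\eta re_n$. The half ball $B_{r/2}(y)\cap\{x_n>y_n\}$ lies in $\Omega_+\cap B_{3r/4}$. Let $h$ be the bounded harmonic function in this half ball that equals $w$ on the curved part of the boundary and $0$ on the flat part. Then $|h|\le r\Theta_+$, and \eqref{barrier} gives $|w-h|\le Cr(\eta\Theta_++\lambda_r)$. By odd reflection there is $b$ with $|b|\le C\Theta_+$ and
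$$
|h(x)-b(x_n-y_n)|\le C\Theta_+|x-y|^2/r .
$$
Lemma \ref{geometry}(3) allows us to replace $x_n-y_n$ by $u_1$, at the cost of $C\eta r\Theta_+$. We conclude that
$$
|w-bu_1|\le Cr\big((\theta^2+\eta)\Theta_++\lambda_r\big)
$$
in $B_{\theta r}\cap\{x_n>y_n\}$. In the rest of $\Omega_+\cap B_{\theta r}$ the same bound follows from \eqref{barrier} and $u_1\le8\eta r$. In $(G_+\setminus\Omega_+)\cap B_{\theta r}$ it holds because $|u|\le2\ell$. Adding the estimates for the two sides,
\begin{equation}\label{preTheta}
\Theta(\theta r)\le C(\theta+\eta/\theta)\Theta(r)+C\lambda_r/\theta .
\end{equation}

\medskip\noindent{\bf Step 2: The stress of $u$ is close to that of $|u|$.}
Let $P=|u|^2|\nabla(u/|u|)|^2$ in $\Omega_+\cup\Omega_-$ and $P=0$ elsewhere. In $\Omega_\pm$ we have $|T(u)-T(|u|)|\le CP$ and $P\le C$.

Let $x\in\Omega_\pm\cap B_{r/2}$ and $t=d(x)\ge2\ell$. By Lemma \ref{geometry}(1) and connectedness, $B_{t/2}(x)\subset G_\pm\cap B_r$. Thus $|\nabla w_\pm(x)|\le C(r\Theta(r)/t+Kt)$. Since $u/|u|$ is a smooth function of $u^\perp/u_1=b_\pm(r)+w_\pm/u_1$, we get
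$$
\sqrt{P(x)}\le C\big(|\nabla w_\pm(x)|+|w_\pm(x)|/t\big)\le C\big(r\Theta(r)/t+Kr\big).
$$
With $s=\max\{2\ell,r\Theta(r)\}$ it follows that $P\le C\min\{1,s^2/d^2\}+CK^2r^2$ in $B_{r/2}$. We apply Lemma \ref{geometry}(2) to the sets $\{d\le2^js\}$ and sum over $j$. The result is
\begin{equation}\label{Pest}
\|P\|_{p,r/2}\le C\big(\Theta(r)+\lambda_r\big)^{1/p}.
\end{equation}

\medskip\noindent{\bf Step 3: Proof of \eqref{decayE}.}
We show that $V$ is close both to a gradient and to a field with small divergence. Put $q=\Pi(r)$, so that $|q-e_n|\le3\eta$ and $|V-q|\le6\eta$. Define
$$
v=\pm\Big(1+\frac{\chi_\pm}{|q|^2}\Big)^{-1/2}\big(|u|-2\ell\big)\ \text{ in }\Omega_\pm,\qquad v=0\ \text{ in the rest of }B_{2r},
$$
and
$$
Y=\frac q2-\frac{(T(u)+\chi I)q}{2|q|^2}.
$$
The function $v$ is Lipschitz, and $|\dv Y|\le CK(1+|\nabla u|)$ by \eqref{inner}.

In $\Omega_\pm\cap B_r$ we have $\pm\nabla|u|=(1+\chi/|V|^2)^{1/2}V$. Since $|\chi|\le\eta$, Lemma \ref{geometry}(4) gives
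$$
|\nabla v-V|\le C\eta|V-q|+CKr\quad\text{in }\Omega_\pm\cap B_r .
$$
Let $F=2(V\cdot q)V-|V|^2q$. In the same sets
$$
-(T(|u|)+\chi I)q=F+\chi\Big(\frac F{|V|^2}-q\Big),\qquad F=|q|^2q+2|q|^2(V-q)+O(|V-q|^2).
$$
The term containing $\chi$ on the right is $O(\eta|V-q|)$, and therefore
$$
|Y-V|\le C\eta|V-q|+CP\quad\text{in }\Omega_\pm\cap B_r .
$$
The remaining part of $B_r$ is the layer $\{|u|\le2\ell\}$. It lies in $\{d\le4\ell\}$, and on it $|V|+|\nabla v|+|Y|\le C(1+|\nabla u|^2)$. From Lemma \ref{geometry}(2), with $s=4\ell$ and $s=r$, and from \eqref{Pest}, we obtain
$$
\|\nabla v-V\|_{p,r/2}+\|Y-V\|_{p,r/2}+r\|\dv Y\|_{p,r/2}\le C\mathcal R,
$$
where $\mathcal R=\eta E(r)+(\Theta(r)+\lambda_r)^{1/p}$.

Let $h$ now be the harmonic function in $B_{r/2}$ with the boundary values of $v$. Then $\Delta(v-h)=\dv(\nabla v-Y)+\dv Y$. The $W^{1,p}$ estimate for the Dirichlet problem gives $\|\nabla v-\nabla h\|_{p,r/2}\le C\mathcal R$, and so $\|V-\nabla h\|_{p,r/2}\le C\mathcal R$. Since $\nabla h-q$ is harmonic,
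$$
\sup_{B_{\theta r}}|\nabla h-\nabla h(0)|\le C\theta\|\nabla h-q\|_{p,r/2}\le C\theta\big(E(r)+\mathcal R\big).
$$
It follows that
\begin{equation}\label{preE}
E(\theta r)\le2\|V-\nabla h(0)\|_{p,\theta r}\le C(\theta+\eta\theta^{-n})E(r)+C\theta^{-n}\big(\Theta(r)+\lambda_r\big)^{1/p}.
\end{equation}
We fix $\theta$, and then $\eta$, so that the first coefficients on the right of \eqref{preTheta} and \eqref{preE} are at most $1/2$. Finally we fix $\e$ according to Lemma \ref{geometry}.
\end{proof}

\section{The key proposition}
We can now sum the changes of the projections and conclude that a solution which is very close to a fold is flat at all smaller scales.

\begin{prop}\label{key}
There is $\delta_0=\delta_0(n,m)>0$ with the following property. Let $u$ be a solution in $B_4$ with
$$
K\le\delta_0,\qquad\sup_{B_4}\big|u-|x_n|\ee\big|\le\delta_0 .
$$
Then $u$ is flat at $(z,s)$ for all $z\in\Lambda\cap B_1$ and $0<s\le1$. In particular $|u(x)|\le2|x-z|$ for $x\in B_1(z)$.
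\end{prop}
\begin{proof}
Suppose that the statement fails for a sequence of solutions that satisfy the hypotheses with constants $\delta\to0$. We suppress the index. By $o(1)$ we denote quantities that tend to zero along the sequence, uniformly in the scale.

\medskip\noindent{\bf Step 1: Choice of a centre.}
For $z\in\Lambda\cap B_3$ let
$$
\rho(z)=\inf\{t>0:\ u\text{ is flat at }(z,s)\text{ for all }s\in[t,1]\}.
$$
Since $|z_n|\le\delta$, we have $\rho(z)\le\tau:=2\delta/\e=o(1)$. By assumption $\rho(z^0)>0$ for some $z^0\in\Lambda\cap B_1$. Thus the function $\Phi(z)=\sqrt{\rho(z)}-\sqrt\tau|z-z^0|$ has a positive supremum over $\Lambda\cap B_3$. Choose $z^*$ with $\Phi(z^*)\ge\frac12\sup\Phi$, and put $\rho=\rho(z^*)$. Then $\rho>0$ and $|z^*-z^0|<1$. The inequality $\Phi(z)\le\Phi(z^*)+\sqrt\rho$ gives $\sqrt{\rho(z)}\le2\sqrt\rho+\sqrt\tau|z-z^*|$, and hence
$$
\rho(z)\le8\rho+2\tau|z-z^*|^2\quad\text{for }z\in\Lambda\cap B_1(z^*).
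$$
We move the origin to $z^*$. Then $|u-|x_n|\ee|\le2\delta$ in $B_1$. By the definition of $\rho$ and continuity,
\begin{equation}\label{touch}
\sup_{B_\rho}\big|u-|x_n|\ee\big|=\e\rho .
\end{equation}
Let $R_0=16/\eta$. Once $\tau\le\eta/8$, the solution has a layer of width $\ell=8\rho+32\tau r^2$ in $B_r$ whenever $R_0\rho\le r\le1/8$. For these $r$,
\begin{equation}\label{geometric}
\lambda_r\le8\rho/r+o(1)\,r .
\end{equation}

\medskip\noindent{\bf Step 2: Summation over the scales.}
Let $r_j=\theta^j/8$, where we consider only those $j\geq0$ for which $r_j\ge R_0\rho$. By \eqref{bsmall}, $\Theta(r_0)+|b_\pm(r_0)|=o(1)$. Away from $\{x_n=0\}$ the solutions converge to $|x_n|\ee$ locally in $C^1$. So $V\to e_n$ boundedly and almost everywhere, and $E(r_0)+|\Pi(r_0)-e_n|=o(1)$.

We iterate \eqref{decayTheta}, and then \eqref{decayE}, using \eqref{geometric}, $\theta\le1/4$ and $p>1$. This gives
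$$
\Theta(r_j)\le C\frac\rho{r_j}+o(1)2^{-j},\qquad E(r_j)\le C\Big(\frac\rho{r_j}\Big)^{1/p}+o(1)2^{-j/p}.
$$
Clearly $|\Pi(r_{j+1})-\Pi(r_j)|\le CE(r_j)$. Evaluating at the point $\pm r_{j+1}e_n/2$, we also see that $|b_\pm(r_{j+1})-b_\pm(r_j)|\le C\Theta(r_j)$. The bounds above are sums of two geometric sequences, and therefore
$$
\Theta(r_j)+|b_\pm(r_j)|\le C\frac\rho{r_j}+o(1),\qquad\|V-e_n\|^p_{p,r_j}\le C\frac\rho{r_j}+o(1).
$$

Let $r=r_j$. Every point of $B_r$ lies in $G_+\cup G_-$ or in $\{|u|\le2\ell\}$, and $|u|\le2r$ in $B_r$. The first estimate thus implies $|u^\perp|\le C\rho+o(1)r$ in $B_r$.

Next let $v=\pm(|u|-2\ell)$ in $\Omega_\pm$ and $v=0$ elsewhere. Then $v(0)=0$, $|\nabla v|\le2$ and $\big||u|-|v|\big|\le2\ell$ in $B_r$. In $\Omega_\pm$ we have $|\nabla v-V|\le C\delta$, and the layer occupies a fraction at most $C\lambda_r$ of $B_r$. The second estimate now gives
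$$
\|\nabla v-e_n\|^{2n}_{2n,r}\le C\|\nabla v-e_n\|^p_{p,r}\le C\rho/r+o(1).
$$
We apply Morrey's inequality to $v-x_n$ and combine the result with the bound for $u^\perp$. We arrive at
\begin{equation}\label{nodrift}
\frac1r\sup_{B_r}\big|u-|x_n|\ee\big|\le C\Big(\frac\rho r\Big)^{\frac1{2n}}+o(1).
\end{equation}
After enlarging $C$, this holds for all $r\in[R_0\rho,1/8]$.

\medskip\noindent{\bf Step 3: The scale $\rho$.}
Consider the solutions $u(\rho x)/\rho$. They are bounded by $2R$ in $B_R$ for $1\le R\le1/\rho$, and their data tend to zero. By Corollary \ref{compact}, a subsequence converges locally uniformly to a pure solution $U$ in $\R^n$. It satisfies $U(0)=0$ and grows at most linearly. By \eqref{nodrift},
$$
\sup_{B_R}\big|U-|x_n|\ee\big|\le CR^{1-\frac1{2n}}\quad\text{for }R\ge R_0 .
$$
Lemma \ref{pure}(2) shows that $U$ is homogeneous of degree one. Letting $R\to\infty$ we get $U=|x_n|\ee$. This contradicts \eqref{touch}.
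\end{proof}

\section{Proof of the main result}
In this section $u$ is a solution in $B_1$, normalized so that
\begin{equation}\label{normal}
\|u\|_{L^2(B_1)}+K\le1 .
\end{equation}
We measure its slope by
$$
S(u,r,z)=\frac1r\big((|u|^2)_{B_r(z)}\big)^{1/2}.
$$
As in \cite{ALS2}, the task is to control the scales at which $S$ is large. Alternatives like the one below also occur in \cite{DS} and \cite{DHN}.

\begin{lem}[A large slope cannot keep growing]\label{dichotomy}
There is $M=M(n,m)\geq 1$ such that the following holds under \eqref{normal}. Let $z\in\Lambda\cap B_{3/4}$, $r\le1/8$ and $S(u,r,z)\ge M$. Then either
$$
S(u,r/2,z)\le S(u,r,z),
$$
or $S(u,s,z)\le M\,S(u,r,z)$ for all $0<s\le r$.
\end{lem}
\begin{proof}
Suppose that $u^k,z^k,r_k$ violate the statement with $M=k$. Put $S_k=S(u^k,r_k,z^k)\ge k$ and
$$
v^k(x)=\frac{u^k(z^k+r_kx)}{r_kS_k}.
$$
These are solutions in $B_1$ with data of size at most $1/k$, and
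\begin{equation}\label{contra}
S(v^k,1,0)=1<S(v^k,1/2,0),\qquad\sup_{s\le1}S(v^k,s,0)>k .
\end{equation}
By Corollary \ref{compact}, a subsequence converges to a pure solution $v$ with $v(0)=0$ and $S(v,1/2,0)\ge1\ge S(v,1,0)$. Let $H$ be the function in Lemma \ref{pure}, formed with $v$. It is nondecreasing, and
$$
S(v,r,0)^2=\frac1{|B_1|}\int_0^1t^{n+1}H(tr)\,dt .
$$
Hence $H$ is a positive constant and $v$ is homogeneous of degree one.

Let $a\in\R^m$ be a unit vector. By Lemma \ref{basic} and \eqref{normal}, Theorem \ref{cjk} applies to $(a\cdot u^k)^\pm$ in $B_{1/4}(z^k)$. It yields
$$
\int_{B_1}|\nabla(a\cdot v^k)^+|^2\int_{B_1}|\nabla(a\cdot v^k)^-|^2\le CS_k^{-4}\to0 .
$$
Since $v(0)=0$, it follows that $a\cdot v$ does not change sign. This is true for every $a$, so the values of $v$ lie on one ray. By Lemma \ref{pure}(3) we may choose coordinates in which $v=\beta|x_n|\ee$ with $\beta>0$.

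For large $k$, Proposition \ref{key} now applies to $8v^k(x/8)/\beta$. It gives $|v^k(x)|\le2\beta|x|$ in $B_{1/8}$. Together with $S(v^k,1,0)=1$, this bounds $S(v^k,s,0)$ for all $s\le1$, independently of $k$. That contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Dividing $u$ by a constant, we may assume \eqref{normal}. Fix $z\in\Lambda\cap B_{3/4}$ and let $s_j=S(u,2^{-j-3},z)$. Then $s_0\le C_1$ and $s_{j+1}\le C_1s_j$ for some $C_1=C_1(n)\geq 1$.

Call an index $j$ bad if $s_j\ge M$ and $s_{j+1}>s_j$. If $j$ is not bad, then $s_{j+1}\le\max\{s_j,C_1M\}$. By induction, $s_j\le C_1M$ up to and including the first bad index, and for all $j$ if there is none. After the first bad index, Lemma \ref{dichotomy} gives $s_j\le C_1M^2$. Thus
\begin{equation}\label{growth}
S(u,r,z)\le C\quad\text{for all }z\in\Lambda\cap B_{3/4}\text{ and }r\le1/8 .
\end{equation}

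Let $x\in B_{1/2}\setminus\Lambda$ and $t=\min\{d(x),1/16\}$. Since $\Delta u=f$ in $B_t(x)$,
$$
|\nabla u(x)|\le C\big(S(u,t,x)+1\big).
$$
If $t=1/16$, the right side is bounded by \eqref{normal}. Otherwise there is $z\in\Lambda\cap B_{3/4}$ with $|x-z|=t$, and $S(u,t,x)\le CS(u,2t,z)\le C$ by \eqref{growth}. Finally $\nabla u=0$ almost everywhere in $\Lambda$. This proves the estimate in $B_{1/2}$, and local Lipschitz continuity in $B_1$ follows by rescaling.
\end{proof}

\section{Structure of the free boundary}
Both parts of the second theorem come from combining Theorem \ref{main1} with \cite{KW}. For the first part we adapt an argument from Section 3 of that paper. For the second we quote its main theorem.

\begin{thm}[{\cite[Theorem 1.2]{KW}}]\label{kw}
Let $u\ge0$ be Lipschitz in a domain and of class $C^2$ in $\{u>0\}$. Let $\chi$ be a Borel function with values in $\{0,1\}$ such that $\chi\ge\one_{\{u>0\}}$ a.e.\ and $\dv(T(u)+\chi I)=0$. Then $\partial\{u>0\}$ is countably $\mathcal H^{n-1}$-rectifiable and has locally finite $\mathcal H^{n-1}$ measure in the domain.
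\end{thm}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $w$ be one of the functions $u_j^\pm$. By Lemma \ref{basic}, $\Delta w$ is a locally finite measure, and by Theorem \ref{main1}, $\nabla w$ is locally bounded. For the mollifications $w_\tau$, the fields $\dv T(w_\tau)=-2\Delta w_\tau\nabla w_\tau$ are therefore bounded in $L^1_{\rm loc}$. Since $T(w_\tau)\to T(w)$ in $L^1_{\rm loc}$, we see that $\dv T(w)$ is a locally finite measure. Summing over $w$ and using \eqref{inner}, we find that the same is true of $\nabla\chi$. If $\chi$ takes finitely many values, the coarea formula shows that each of its level sets has locally finite perimeter. This proves the first statement.

In the setting of the second statement, $|u|$ is locally Lipschitz by Theorem \ref{main1} and harmonic where it is positive by Lemma \ref{basic}. Moreover $T(|u|)=T(u)$. Hence Theorem \ref{kw} applies to $|u|$ in $B_r$ for every $r<1$.
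\end{proof}

\end{document}
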